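\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{question*}{Questions}
\numberwithin{equation}{proposition}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\fb}{\mathfrak{b}}

\title{The Hopf--Singer Conjecture for Quasi-Projective Varieties\\ with Large Algebraic Fundamental Group}
\author{Claude}
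\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hopf sign inequality and Singer's vanishing for smooth complex quasi-projective varieties whose fundamental group has a residually finite quotient that is infinite on every curve and around every boundary divisor. Neither linearity of the group nor positivity of the logarithmic cotangent bundle is assumed. Both statements follow from a uniform bound: a finite Galois cover which is highly ramified at infinity and contains no curve of small degree has, outside the middle dimension, Betti numbers negligible compared with its degree.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec_intro}

Heinz Hopf asked in the 1930s whether a closed non-positively curved manifold of dimension $2n$ satisfies $(-1)^n\chi\geq0$. William Thurston extended the question to aspherical manifolds, and Isadore Singer proposed the stronger statement that the $L^2$-Betti numbers vanish outside the middle dimension (see \cite[Chapter 11]{Luck}). For projective manifolds there are positive answers under hypotheses of several kinds: K\"ahler hyperbolicity (\cite{Gromov}), a semismall Albanese map together with a residually finite fundamental group (\cite{DL}), and, for the sign of $\chi$, a large linear representation (\cite{AW,DW}). Here largeness is meant in the sense of J\'anos Koll\'ar (\cite{Kollar}). Donu Arapura has conjectured that largeness alone forces such a vanishing in towers of finite \'etale covers of a projective variety (\cite[Conjecture 3.3]{Arapura}).\\

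Less is known for open varieties, where the search for statements of this type was proposed by Ya Deng and Botong Wang (\cite[\S1.2]{DW}). The sign of the Euler characteristic has been determined for smooth subvarieties of semi-abelian varieties (\cite{FK}), for varieties with nef logarithmic cotangent bundle (see \cite{AMP,AM}), and for Hermitian locally symmetric spaces (\cite{AT}). These results rest on the positivity of logarithmic differential forms. In this article we obtain both the sign and the $L^2$-vanishing for open varieties from a hypothesis on the fundamental group only.\\

Let $X$ be a smooth connected complex projective variety of dimension $n\geq1$, let $D\subseteq X$ be a simple normal crossings divisor, and let $U=X-D$. A homomorphism $\rho:\pi_1(U)\rightarrow\Gamma$ is \underline{large} if, for every irreducible closed curve in $U$, the fundamental group of its normalisation has infinite image in $\Gamma$. In \S\ref{sec_sections}, we study finite Galois covers $V\rightarrow U$ without curves of small degree, and construct sections on $V\times V$ vanishing to high order along the diagonal (Proposition \ref{prop_diagonal}). In \S\ref{sec_HR}, we derive from the Hodge--Riemann relations an inequality for fibred projective manifolds (Proposition \ref{prop_HR}). In \S\ref{sec_boundary}, we combine the two to bound the number of primitive classes on a compactification of $V$ which vanish on its boundary (Theorem \ref{thm_primitive}). In \S\ref{sec_betti}, we deduce our main result.

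\begin{theorem}[Theorem \ref{thm_uniform}, Corollary \ref{cor_singer}, Corollary \ref{cor_aspherical}]\label{thm_main}
Let $U=X-D$ be as above, and measure degrees of curves by an ample line bundle on $X$.\\
(1) For every $\varepsilon>0$ there is a number $d$ with the following property. Let $V\rightarrow U$ be a connected finite \'etale Galois cover with group $G$. If every irreducible closed curve in $V$ has degree at least $d$, and the ramification index along every component of $D$ is at least $d$, then
\[ b_k(V)\leq\varepsilon\,|G|\qquad\text{for all }k\neq n. \]
(2) Let $\rho:\pi_1(U)\twoheadrightarrow\Gamma$ be large, with $\Gamma$ residually finite. Assume that the meridian of every component of $D$ has infinite order in $\Gamma$. Then the $L^2$-Betti numbers of the associated $\Gamma$-cover vanish outside degree $n$, and
\[ (-1)^n\chi(U)\geq0. \]
(3) The conclusions of (2) hold for the universal cover if $U$ is aspherical, $\pi_1(U)$ is residually finite, and no loop at infinity\footnote{By a loop at infinity we mean the image of a circle around $0$ under a holomorphic map $f$ from a disc to $X$ with $f^{-1}(D)=\{0\}$.} is null-homotopic in $U$.
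\end{theorem}

The case $D=\varnothing$ is permitted, but our subject is the boundary. The covers in (1) have unbounded ramification. Moreover their boundaries may be swept out by curves of bounded degree, so that Seshadri constants need not grow there. We therefore have no control over the base loci of our linear systems at infinity. The inequality of \S\ref{sec_HR} is designed to need none: it is enough that the base divisor annihilates one cohomology class, away from the diagonal, and removes little volume.

\begin{remark}
(1) Neither geometric hypothesis in Theorem \ref{thm_main}.2 can be dropped. An abelian surface minus a point has large fundamental group and $\chi=-1$. The blow-up of $\mathbf{G}_m^3$ at a point has meridians of infinite order in a toric compactification, and $\chi=2$.\\
(2) Three ingredients have precedents. The growth of Seshadri constants on \'etale covers of projective varieties is due to Gabriele Di Cerbo and Luca Di Cerbo (\cite{DD}). Differentiating sections in a parameter is a device of Lawrence Ein, Oliver K\"uchle and Robert Lazarsfeld (\cite{EKL}). The idea of bounding a space of primitive classes by restricting a tensor to the diagonal, and estimating Hodge norms with the first factor expanded, appears in work of Kai Xu on Calabi--Yau varieties (\cite[\S14]{Xu}). We do not use the results of these papers.
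\end{remark}

\begin{question*}
The following are not settled here.\\
(1) Does Theorem \ref{thm_main}.2 hold without residual finiteness?\\
(2) If every loop at infinity has infinite order in $\Gamma$, does it extend to all perverse sheaves on $U$?
\end{question*}

\section*{Conventions}
Varieties are over $\CC$, and cohomology has real coefficients. A line bundle or cohomology class and its pullbacks are denoted by the same letter, as are a divisor and its class.\\\\
A projective variety with quotient singularities is a rational homology manifold. Its cohomology is pure, and satisfies Poincar\'e duality, the weak and hard Lefschetz theorems, and the Hodge--Riemann relations (\cite[\S1]{Steenbrink}, \cite[5.3.1]{Saito}). For Castelnuovo--Mumford regularity, vanishing theorems, Seshadri constants and volumes we refer to \cite{Laz}.

\section{Sections on covers and the diagonal}\label{sec_sections}

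This section produces the linear system used in \S\ref{sec_boundary}. We keep $X$, $D$, $U$ from \S\ref{sec_intro}, and make the following choices once and for all.\\

Fix a transcendence basis $x_1,\dots,x_n$ of $\CC(X)$, with dual derivations $\partial_1,\dots,\partial_n$. Fix a very ample line bundle $B$, so positive that
\[ L:=\omega_X(D)\otimes B^{n+1} \]
is very ample and has a non-zero section $s$ as follows: $\mathrm{div}(s)$ contains $D$ and the locus where $(x_1,\dots,x_n)$ is not an \'etale map to $\mathbf{A}^n$, and it dominates the polar divisor of each $\partial_i$. Fix $r\geq1$ such that $B^r\otimes L^{-1}$ is globally generated.

\begin{definition}[large covers]\label{def_cover}
A \underline{cover} is a connected finite \'etale Galois map $V\rightarrow U$. We write $G$ for its group, $\pi:Y\rightarrow X$ for the normalisation of $X$ in $V$, and
\[ \partial Y=Y-V,\qquad N=\int_Yc_1(L)^n=|G|\int_Xc_1(L)^n. \]
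The \underline{degree} of an irreducible closed curve in $V$ is the degree of $L$ on its closure in $Y$. The cover is \underline{$d$-large} if all these degrees are at least $d$. A statement holds for \underline{sufficiently large} covers if there is a $d$ such that it holds for all $d$-large covers.
\end{definition}

The last notion is unchanged if $L$ is replaced by another ample line bundle. A $d$-large cover has $N\geq d$, as one sees from the preimage of a general curve section of $X$. By Abhyankar's lemma, $Y$ has quotient singularities.\\

For $a\geq0$, put $R_a=s^{-a}H^0(Y,L^a)\subseteq\CC(V)$. These spaces increase with $a$, and $R_aR_b\subseteq R_{a+b}$. The invariants $R_a^G$ have dimension $h^0(a):=\dim H^0(X,L^a)$, which does not depend on the cover. Finally, put
\[ \CE=\pi_*\omega_Y\otimes B^{n+1},\qquad T=H^0(X,\CE). \]

\begin{lemma}\label{lem_basic}
(1) We have $\partial_iR_a\subseteq R_{a+2}$.\\
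(2) The sheaf $\CE$ is $0$-regular with respect to $B$. The space $T$ is a $G$-stable subspace of $H^0(Y,L)$, and for every $x\in U$ it surjects onto the fibre $\CE(x)=\bigoplus_{y\in\pi^{-1}(x)}L(y)$.
\end{lemma}

\begin{proof}
(1) As $Y$ is normal, we may check this at the generic points of its divisors. There, the differential of an element of $R_a$ is $s^{-a}$ times a section of $L^a\otimes\pi^*\Omega^1_X(\log\mathrm{div}(s)_{\mathrm{red}})$. Contraction with $\partial_i$ adds a pole of at most $2\,\mathrm{div}(s)$.\\
(2) Let $\tilde Y\rightarrow Y$ be a resolution. Then $\CE$ is the direct image of $\omega_{\tilde Y}\otimes B^{n+1}$, so regularity follows from the Grauert--Riemenschneider and Kawamata--Viehweg vanishing theorems. In particular $\CE$ is globally generated. The Hurwitz formula gives an inclusion $\omega_Y\subseteq\pi^*\omega_X(D)$, which is an equality on $V$.
\end{proof}

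\begin{proposition}\label{prop_finite}
Fix $c\geq1$. For sufficiently large covers:\\
(1) every subspace $T'\subseteq T$ of codimension at most $c$ has finitely many common zeros in $V$;\\
(2) $T$ separates $c$-jets at any two distinct points of $V$ simultaneously.
\end{proposition}

\begin{proof}
(1) Regularity has two consequences. First, the kernel of $T\otimes\CO_X\rightarrow\CE$ becomes globally generated after twisting by $B$.\footnote{On the projective space of $B$, the kernel of $T\otimes\CO\rightarrow\CE$ is $1$-regular.} Second, $T\otimes H^0(B^r)\rightarrow H^0(\CE\otimes B^r)$ is onto. Hence, for each $\varphi\in H^0(Y,B^r)$, multiplication $\varphi:\CE\rightarrow\CE\otimes B^r$ lifts to a map $\tilde\varphi:T\otimes\CO_X\rightarrow T\otimes B^r$.\\\\
Let $\PP$ be the projective space of non-zero functionals $\lambda$ on $T/T'$. Let $Z\subseteq\PP\times X$ be the set of pairs $(\lambda,x)$ such that $\lambda$ factors through $\CE(x)$ and $\lambda\wedge(\lambda\circ\tilde\varphi(x))=0$ for all $\varphi$. By the above, $Z$ is cut out by sections of the very ample bundle $\CO(2)\boxtimes B^r$. By B\'ezout's theorem, the degrees of its components are bounded in terms of $c$, independently of the cover.\\\\
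For $x\in U$, the sections $\varphi$ take arbitrary values on $\pi^{-1}(x)$, by Lemma \ref{lem_basic}.2 and the choice of $r$. Their common eigenvectors in $\CE(x)^\vee$ are therefore the multiples of the evaluations $\mathrm{ev}_y$, $y\in\pi^{-1}(x)$. So $y\mapsto(\mathrm{ev}_y,\pi(y))$ is a bijective morphism from the zero set of $T'$ in $V$ to $Z\cap(\PP\times U)$. If these sets are infinite, general hyperplane sections give a curve of bounded degree in the latter. The corresponding curve in $V$ maps birationally to it, so also has bounded degree. This is impossible for sufficiently large covers.\\\\
(2) Put $j=2r(c+n)$, and apply (1) to the sections vanishing to order $j$ at a point $y\in V$. It shows that the Seshadri constant of $L$ at $y$ is at least $j$, so that of $B$ is at least $2(c+n)$. Take a resolution of $Y$ which is an isomorphism over $V$, and blow up two points of $V$, with exceptional divisors $E_1,E_2$. By averaging, $B-(c+n)(E_1+E_2)$ is nef, so $(n+1)B-(c+n)(E_1+E_2)$ is nef and big. Kawamata--Viehweg vanishing gives the claim.
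\end{proof}

For $a\geq1$, let $\Sigma_a=(H^0(Y,L^a)\otimes T)^G$. This is a space of sections of $L^a\boxtimes L$ on $Y\times Y$. Let $\Sigma_a(M)$ be the subspace of those vanishing to order at least $M$ along the diagonal $\Delta\subseteq V\times V$.

\begin{proposition}\label{prop_diagonal}
There is a constant $A_0$ with the following property. Let $M\geq1$ and $a\geq A_0M$. Then, for sufficiently large covers, the base ideal $\fb$ of $\Sigma_a(M)$ on $V\times V$ agrees with $I_\Delta^M$ outside a closed subset of dimension less than $n$.
\end{proposition}

\begin{proof}
Since $h^0$ is eventually a polynomial, we can choose $A_0\geq4$ such that
\begin{equation}\label{eqn_A0}
h^0(a+2M)<(1+2^{-n})\,h^0(a-2M-1)\qquad\text{whenever }M\geq1,\ a\geq A_0M.
\end{equation}
Let $\beta(j)=\binom{j+n-1}{n}$ be the number of multi-indices $\nu$ with $|\nu|<j$. Note that $\beta(M)\geq2^{-n}\beta(2M)$.\\\\
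Dividing by powers of $s$, we view sections as rational functions, so that $\Sigma_a\subseteq\Sigma_{a+1}$. Write $\partial'$ and $\partial''$ for derivatives in the first and second variables. By Lemma \ref{lem_basic}.1,
\[ \partial'_i\,\Sigma_a(j)\subseteq\Sigma_{a+2}(j-1),\qquad\tau_\nu(\sigma):=\tfrac1{\nu!}(\partial''^\nu\sigma)|_\Delta\in R^G_{a+1+2|\nu|}\quad(\sigma\in\Sigma_a). \]
The subspace $\Sigma_a(j)$ is defined by the vanishing of the Taylor coefficients $\tau_\nu$ with $|\nu|<j$.\\\\
\underline{Step 1}. The zero set $Z$ of $\fb$ has finite fibres over both factors.\\\\
The codimension of $\Sigma_a(M)$ in $\Sigma_a$ is at most $c=\beta(M)h^0(a+2M)$. Let $x\in V$. There is a section $g\in H^0(Y,L^a)$ which is non-zero at $x$ and vanishes on the rest of its orbit. For $t\in T$, the $G$-average of $g\otimes t$ restricts on $\{x\}\times V$ to a non-zero multiple of $t$. So restriction $\Sigma_a\rightarrow T$ is onto (this holds for every $a\geq1$), and Proposition \ref{prop_finite}.1 shows that $Z\cap(\{x\}\times V)$ is finite.\\\\
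In the same way, the restriction of $\Sigma_a$ to $V\times\{y\}$ contains $gT$ for each $g\in H^0(X,L^{a-1})$. So $Z\cap(V\times\{y\})$ is finite away from the zeros of $g$. Finitely many such $g$ have no common zero, which proves the assertion.\\\\
\underline{Step 2}. We count conditions in two ways.\\\\
Put $a'=a-2M$ and $Q=\dim\Sigma_{a'}/\Sigma_{a'}(2M)$. Let $\kappa_j$ be the dimension over $\CC(X)$ of the span of the vectors $(\tau_\nu(\sigma))_{|\nu|=j}$, for $\sigma\in\Sigma_{a'}(j)$. Projection to $\kappa_j$ suitable coordinates is injective on this span. Hence
\begin{equation}\label{eqn_upper}
Q\leq\Big(\sum_{j<2M}\kappa_j\Big)h^0(a+2M),\qquad\sum_{j<2M}\kappa_j\leq\beta(2M).
\end{equation}
Now fix a general $x\in V$. By Proposition \ref{prop_finite}.2 and the surjectivity of $\Sigma_1\rightarrow T$, there are $\beta(2M)$ sections $\sigma_i\in\Sigma_1$ whose restrictions to $\{x\}\times V$ have independent jets of order $<2M$ at $x$. This persists for nearby $x$. If $\sum g_i\sigma_i\in\Sigma_{a'}(2M)$, with $g_i\in R^G_{a'-1}$ functions of the first variable, then all $g_i$ vanish near $x$, hence identically. So
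\begin{equation}\label{eqn_lower}
Q\geq\beta(2M)\,h^0(a'-1).
\end{equation}
\underline{Step 3}. The only component of $Z$ of dimension at least $n$ is $\Delta$.\\\\
Suppose $Z_1$ is another. By Step 1, it has dimension $n$ and is generically \'etale over both factors. Let $\sigma\in\Sigma_{a'}(2M)$. For $|\nu|\leq M$ we have $\partial'^\nu\sigma\in\Sigma_a(M)$, so these derivatives vanish on $Z_1$. As $Z_1$ is locally a graph over the second factor at its general points, $\sigma$ vanishes to order at least $M$ at those points.\\\\
Take a general $(x,y)\in Z_1$ and repeat the proof of (\ref{eqn_lower}), using jets of order $<2M$ at $x$ together with jets of order $<M$ at $y$. We get $Q\geq(\beta(2M)+\beta(M))h^0(a'-1)$. Together with (\ref{eqn_upper}), this contradicts (\ref{eqn_A0}).\\\\
\underline{Step 4}. We have $\fb=I_\Delta^M$ at the generic point of $\Delta$.\\\\
Let $z_i$ be the coordinate $x_i$ of the second factor minus that of the first. A section $\sigma$ of order at least $j$ has the leading form $\sum_{|\nu|=j}\tau_\nu(\sigma)z^\nu$. By Nakayama's lemma, it suffices to show that the leading forms of $\Sigma_a(M)$ span all forms of degree $M$ over $\CC(X)$. If they do not, they are annihilated by a non-zero $\lambda\in\CC(X)[\partial_z]$, homogeneous of degree $M$.\\\\
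Let $0\leq j<M$, and let $\sigma\in\Sigma_{a'}(M+j)$ have leading form $p$. For $|\nu|=j$, the section $\partial'^\nu\sigma\in\Sigma_a(M)$ has leading form $(-\partial_z)^\nu p$. So $p$ is annihilated by the linearly independent operators $\lambda\partial_z^\nu$, $|\nu|=j$. Summing over $j$ gives $\sum_{i<2M}\kappa_i\leq\beta(2M)-\beta(M)$. Now (\ref{eqn_upper}) and (\ref{eqn_lower}) contradict (\ref{eqn_A0}). By Steps 3 and 4, the support of $I_\Delta^M/\fb$ has dimension less than $n$.
\end{proof}

\section{A Hodge--Riemann inequality}\label{sec_HR}

This section is independent of the previous one. Let $1\leq k<n$ and $m=n+k$. Here and in \S\ref{sec_boundary}, the letter $C$ stands for positive constants depending only on $n$.\\

Let $W$ be a connected projective manifold of dimension $m$. Let $W\rightarrow S$ be a surjection onto a projective variety of dimension $k$, with connected general fibre $F$. Let $\gamma$ be the pullback of a positive multiple of a very ample class on $S$, and put $v=\int_S\gamma^k$. Thus $\gamma^k=v[F]$ and $\gamma^{k+1}=0$. Let $\xi$ be a K\"ahler class on $W$, and put $\eta=\gamma+\xi$.\\

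We represent $\gamma$ by the pullback of a Fubini--Study form, $\xi$ by a K\"ahler form, and $\eta$ by their sum. The \underline{Hodge norm} $\|x\|$ of a class $x$ is the $L^2$-norm of its $\eta$-harmonic representative. It is the least $L^2$-norm of a closed representative.

\begin{lemma}\label{lem_norm}
(1) We have $\|x\|=\sup\{\int xy:\|y\|\leq1\}$. Multiplication by $\gamma$ or $\xi$ has operator norm at most $C$.\\
(2) There is $c_m>0$, depending only on $m$, such that every real $(1,1)$-class $e$ satisfies
\[ \|e\|^2=-\frac{\int e^2\eta^{m-2}}{(m-2)!}+c_m\frac{(\int e\eta^{m-1})^2}{\int\eta^m}. \]
(3) Every real $(k,k)$-class $y$ satisfies $(-1)^k\int y^2\eta^{n-k}\geq-C\|\eta^{n-k+1}y\|^2$.
\end{lemma}

\begin{proof}
For (1), use the Hodge star and the inequalities $0\leq\gamma,\xi\leq\eta$ of forms. For (2), write $e$ as a primitive class plus a multiple of $\eta$. For (3), note that $m-2k=n-k$, and write $y=y_0+\eta y_1$ with $y_0$ primitive. The two summands are orthogonal for the quadratic form in question, and the first contributes non-negatively. The Lefschetz decomposition gives $\|\eta y_1\|\leq C\|\eta^{n-k+2}y_1\|=C\|\eta^{n-k+1}y\|$.
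\end{proof}

Part (2) also applies to $(F,\xi|_F)$, with $n$ in place of $m$. In particular, the Hodge norm $\|e|_F\|$ does not depend on the general fibre.

\begin{lemma}\label{lem_adiabatic}
For every real $(1,1)$-class $e$ on $W$, we have
\begin{align*}
(1)\qquad&\|e\xi^{n-1}\|^2\leq C\bigg(\sum_{i<k}\Big|\int e^2\gamma^i\xi^{m-2-i}\Big|+\frac{(\int e\eta^{m-1})^2}{\int\eta^m}\bigg);\\
(2)\qquad&\|e\gamma^k\|^2\leq Cv\,\|e|_F\|^2.
\end{align*}
\end{lemma}

The point of (1) is that the term $i=k$, which will be the largest term of $\|e\|^2$, is absent.

\begin{proof}
(1) At a point of $W$, choose an $\eta$-unitary basis diagonalising $\gamma$, with eigenvalues $\mu_1,\dots,\mu_k,0,\dots,0$ in $[0,1]$. Call the last $n$ directions vertical, and put $\mu=\mu_1\cdots\mu_k$. Let $\xi_0$ be the vertical part of $\xi$. The remaining eigenvalues of $\xi$ are $1-\mu_j\leq1-\mu$, so $|\xi-\xi_0|^2\leq C(1-\mu)$.\\\\
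Let $\phi$ be the harmonic representative of $e$, and $\phi_0$ the trace-free part of its vertical block. Then $\phi_0\wedge\xi_0^{n-1}=0$, and $\phi_0$ is orthogonal to $\phi-\phi_0$. Therefore
\[ |\phi\wedge\xi^{n-1}|^2\leq C\big(|\phi-\phi_0|^2+(1-\mu)|\phi_0|^2\big)=C\big(|\phi|^2-\mu|\phi_0|^2\big). \]
Only the vertical block of $\phi$ survives multiplication by $\gamma^k$. The pointwise Hodge--Riemann relation in the vertical directions gives
\[ -\frac{\phi^2\wedge\gamma^k\wedge\xi^{n-2}}{k!\,(n-2)!}\leq\mu|\phi_0|^2\,\frac{\eta^m}{m!}. \]
Integrating these two inequalities, we get
\[ \|e\xi^{n-1}\|^2\leq C\Big(\|e\|^2+\frac{\int e^2\gamma^k\xi^{n-2}}{k!\,(n-2)!}\Big). \]
Insert Lemma \ref{lem_norm}.2 and expand $(\gamma+\xi)^{m-2}$. The terms containing $\gamma^k$ cancel.\\\\
(2) Let $\psi$ be a harmonic form of degree $2n-2$ with $\|\psi\|\leq1$. Restriction to a fibre does not increase pointwise norms, and $\gamma^k\wedge\eta^n\leq\eta^m$. Averaging over $S$ against $\gamma^k$, we find a general fibre $F$ with $v\|\psi|_F\|^2_{L^2}\leq C$. Then $|\int\psi e\gamma^k|=v|\int_F\psi e|\leq Cv^{1/2}\|e|_F\|$. Conclude by Lemma \ref{lem_norm}.1.
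\end{proof}

\begin{proposition}\label{prop_HR}
Write $\xi=\theta+e$ and $e=e_1+e_2$, where all terms are real $(1,1)$-classes. Let $u$ be a real $(k,k)$-class, and let $b$ and $I$ be real numbers. Assume
\[ u\gamma=0,\qquad u\theta^{n-k+1}=0,\qquad u\theta e=0,\qquad ue=b[F]e_1,\qquad\int_Fe_1\xi^{n-1}=-I. \]
Put $\delta=\|e\xi^{n-1}\|+\|e_2\gamma^k\|$. Then
\[ \Big|\int u^2\theta^{n-k}\Big|\geq\frac{b^2}{v^2}\bigg(\binom{n-1}{k}^{-1}vI-C\delta\,(\|e\|+\delta)\bigg). \]
\end{proposition}

\begin{proof}
We correct $u$ by a multiple of $e$ so as to make it almost primitive. Put $c=b/v$. Since $u\gamma=0$ and $u\theta e=0$,
\[ \eta^{n-k}u=\xi^{n-k}u=u\theta^{n-k}+ue\xi^{n-k-1}=u\theta^{n-k}+c\,e_1\gamma^k\xi^{n-k-1}. \]
Define
\[ \lambda=(-1)^{k+1}\binom{n-1}{k}^{-1},\qquad P=\lambda\sum_{i=0}^{k-1}\binom{k-n}{i}\gamma^i\xi^{k-1-i}. \]
Treat $\gamma$ and $\xi$ for a moment as variables, and work in $\RR[\gamma,\xi^{\pm1}]/(\gamma^{k+1})$. As $\lambda\binom{k-n}{k}=-1$, the binomial series gives $P-\gamma^k\xi^{-1}=\lambda\xi^{n-1}(\gamma+\xi)^{k-n}$. Hence
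\[ \eta^{n-k}P=\gamma^k\xi^{n-k-1}+\lambda\xi^{n-1}. \]
This identity involves no negative powers, so it holds in cohomology. Put $z=ceP$ and $y=u-z$. Then
\[ \eta^{n-k}y=u\theta^{n-k}-cR,\qquad\text{where }R=\lambda e\xi^{n-1}+e_2\gamma^k\xi^{n-k-1}. \]
By Lemma \ref{lem_norm}.1, $\|R\|\leq C\delta$ and $\|z\|\leq C|c|\,\|e\|$. The hypotheses give $\eta\cdot u\theta^{n-k}=0$, so $\eta^{n-k+1}y=-c\eta R$. Lemma \ref{lem_norm}.3 now yields
\[ (-1)^k\int y^2\eta^{n-k}\geq-Cc^2\delta^2. \]
On the other hand, $zu\theta^{n-k}=0$ and $\int uR=\lambda\int ue\xi^{n-1}=-\lambda bI$. So
\[ \int y^2\eta^{n-k}=\int u^2\theta^{n-k}+\lambda\frac{b^2I}{v}+c\int zR. \]
The last term has absolute value at most $Cc^2\delta\|e\|$. Since $(-1)^k\lambda=-\binom{n-1}{k}^{-1}$, the result follows.
\end{proof}

\section{Classes vanishing on the boundary}\label{sec_boundary}

We return to the notation of \S\ref{sec_sections}. No assumption on ramification is made in this section. For $1\leq k<n$, let
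\[ P^k=\{\alpha\in H^k(Y):\ c_1(L)^{n-k+1}\alpha=0,\ \ \alpha|_{\partial Y}=0\}. \]
This is a sub-Hodge structure of the primitive cohomology. So the form $\langle\alpha,\alpha'\rangle=\int_Y\alpha\alpha'c_1(L)^{n-k}$ is non-degenerate on it.

\begin{theorem}\label{thm_primitive}
There is a constant $C_0$ such that, for every integer $M\geq1$, all sufficiently large covers satisfy $\dim P^k\leq C_0N/M^{n-k}$ for $1\leq k<n$.
\end{theorem}

\begin{proof}
Put $b=\dim P^k$ and $m=n+k$. Let $A\geq A_0\geq4$ be an integer, to be fixed at the end in terms of $n$ and $A_0$ only, and put $a=AM$. Take the cover so large that Proposition \ref{prop_diagonal} applies and $N\geq2^{n+1}AM^n$.\\\\
\underline{Step 1}. We construct the class $u$.\\\\
Let $S\subseteq Y$ be the preimage of the intersection of $n-k$ general members of $|L|$ on $X$. It is irreducible of dimension $k$, and $\int_Sc_1(L)^k=N$. It has quotient singularities, since these members and $D$ have normal crossings, and it is smooth over $U$. Let $\Delta_S\subseteq S\times Y$ be the graph of the inclusion, and let $h_1,h_2$ be the pullbacks of $c_1(L)$ from the two factors.\\\\
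The exceptional set of Proposition \ref{prop_diagonal} meets $S\times Y$ in dimension less than $k$. Let $Z'$ be the closure of this intersection, and put
\[ \mathcal{B}=Z'\ \cup\ \big((S\cap\partial Y)\times Y\big)\ \cup\ \big(S\times\partial Y\big). \]
Outside $\mathcal{B}$, the variety $S\times Y$ is smooth and $\Sigma_a(M)$ generates the ideal $I_{\Delta_S}^M$.\\\\
Choose bases $\alpha_j$ and $\alpha_j^\vee$ of $P^k$ with $\langle\alpha_i,\alpha_j^\vee\rangle=\delta_{ij}$, and put
\[ u=\sum_j\alpha_j|_S\otimes\alpha_j^\vee\ \in H^{2k}(S\times Y). \]
This class is real and of type $(k,k)$. It satisfies
\begin{equation}\label{eqn_u}
\int_{\Delta_S}u=b,\qquad\Big|\int u^2h_2^{n-k}\Big|=b,\qquad uh_2^{n-k+1}=0,\qquad uh_1=0.
\end{equation}
Only the last equality needs an argument. By weak Lefschetz, every class in $H^{k-2}(S)$ comes from $Y$. For $\alpha\in P^k$, such a class pairs to zero with $c_1(L)\alpha|_S$, because $\alpha$ is primitive. So $c_1(L)\alpha|_S=0$ by Poincar\'e duality.\\\\
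Finally, $u$ restricts to zero on each of the three pieces of $\mathcal{B}$. For $Z'$ this holds for dimension reasons, and for the other two by the definition of $P^k$.\\\\
\underline{Step 2}. We construct the manifold $W$.\\\\
Put $\theta_0=ah_1+h_2$, so that $\int\theta_0^m=\binom mk a^kN^2$. For $p\geq1$, consider all sections of $L^{pa}\boxtimes L^p$ on $S\times Y$ which vanish to order at least $pM$ at the generic point of $\Delta_S$. On a smooth model carrying the exceptional divisor $E$ of the blow-up of $\Delta_S$, they form the complete linear system $|p(\theta_0-ME)|$.\\\\
These sections are defined by the vanishing of $\binom{pM+n-1}{n}$ Taylor coefficients in the second variable. By Lemma \ref{lem_basic}.1, each coefficient may be viewed as an element of $H^0(S,L^{p(a+3M)})$. Therefore
\[ \mathrm{vol}(\theta_0-ME)\geq\binom mk\big(a^kN^2-(a+3M)^kM^nN\big)>0. \]
Let $\fb_p\subseteq\CO_{S\times Y}$ be their base ideal. By Step 1, $\fb_p=I_{\Delta_S}^{pM}$ outside $\mathcal{B}$. Let $W'$ be the blow-up of $\fb_p$. Let $W\rightarrow W'$ be a resolution admitting an effective divisor $H'$ which lies over the singular locus of $W'$, and such that $-H'$ is relatively ample. Write
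\[ \fb_p\CO_W=\CO_W(-pH),\qquad\xi_0=\theta_0-H. \]
Then $\xi_0$ is nef. Both $H-ME$ and $H'$ are effective and lie over $\mathcal{B}$.\\\\
The volume of a big divisor is the limit superior of its normalised moving self-intersection numbers (\cite[11.4.11]{Laz}). So we can fix $p$ such that
\begin{equation}\label{eqn_loss}
\int\theta_0^m-\int\xi_0^m\leq\binom mk(a+4M)^kM^nN.
\end{equation}
We apply \S\ref{sec_HR} to the projection $W\rightarrow S$, with
\[ \gamma=Aa\,h_1,\qquad v=(Aa)^kN. \]
\underline{Step 3}. We estimate intersection numbers.\\\\
The left side of (\ref{eqn_loss}) equals $\sum_j\int H\theta_0^j\xi_0^{m-1-j}$, and every summand is non-negative. As $A\theta_0-\gamma$ is nef, we get
\begin{equation}\label{eqn_global}
0\leq\int H\gamma^i\theta_0^j\xi_0^{m-1-i-j}\leq CA^{i-k}vM^n.
\end{equation}
Since $H^2=H(\theta_0-\xi_0)$, the same upper bound holds for $|\int H^2\gamma^i\xi_0^{m-2-i}|$.\\\\
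Now let $F$ be a very general fibre of $W\rightarrow S$. For $j$ divisible by $p$, the space $H^0(W,j\xi_0)$ is contained in $H^0(S,L^{ja})\otimes H^0(Y,L^j)$. Its span over $\CC(S)$ has dimension at most $h^0(F,j\xi_0)$. Projecting to that many coordinates of $H^0(Y,L^j)$, we obtain
\[ h^0(W,j\xi_0)\leq h^0(S,L^{ja})\,h^0(F,j\xi_0). \]
Letting $j\rightarrow\infty$ gives $\int\xi_0^m\leq\binom mk a^kN\int_F\xi_0^n$. By (\ref{eqn_loss}),
\begin{equation}\label{eqn_fibre}
\int_F\xi_0^n\geq N-(1+4/A)^kM^n\geq N/2.
\end{equation}
Write $H|_F=ME_F+H_F$. Here $E_F=E\cap F\cong\PP^{n-1}$ is the exceptional divisor of the blow-up of a smooth point, and $H_F$ is effective and disjoint from $E_F$. We have
\[ N-\int_F\xi_0^n=\sum_j\int_FHh_2^j\xi_0^{n-1-j}=M^n+\sum_j\int_FH_Fh_2^j\xi_0^{n-1-j}. \]
By (\ref{eqn_fibre}), every term of the last sum lies between $0$ and $CM^n/A$. Since $H_F^2=H_F(h_2-\xi_0)$, it follows that
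\begin{equation}\label{eqn_horizontal}
\Big|\int_FH_F\xi_0^{n-1}\Big|+\Big|\int_FH_F^2\xi_0^{n-2}\Big|\leq CM^n/A.
\end{equation}
Thus base components over $S\times\partial Y$ which dominate $S$ may exist, but they are small.\\\\
\underline{Step 4}. We apply Proposition \ref{prop_HR}.\\\\
For $t>0$, the class $\xi_0+t(h_1+h_2)$ is ample on $W'$. So for $0<t'\ll t$ we obtain a K\"ahler class $\xi=\theta+e$ on $W$ by setting
\[ \theta=\theta_0+t(h_1+h_2),\qquad e=-H-t'H'. \]
Put $e_1=-ME$ and $e_2=e-e_1$. A prime divisor lying over $\mathcal{B}$ maps into one of its three pieces, so its class annihilates $u$. Hence $ue_2=0$.\\\\
The divisor $E$ maps to $\Delta_S\cong S$, on which $u$ is $b$ times the class of a point. So $uE=b[F]E$ and $u\theta E=0$. Also $\xi|_{E_F}=c_1(\CO(M))$, so $\int_Fe_1\xi^{n-1}=-M^n$. Together with (\ref{eqn_u}), this verifies the hypotheses of Proposition \ref{prop_HR}, with $I=M^n$.\\\\
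Take $t$ and $t'$ so small that $|\int u^2\theta^{n-k}|=(1+t)^{n-k}b\leq2b$, and that the estimates of Step 3 hold for the perturbed classes, up to a factor of $2$. By (\ref{eqn_global}) and (\ref{eqn_fibre}),
\[ \Big|\int e\eta^{m-1}\Big|\leq CvM^n,\qquad\int\eta^m\geq v\int_F\xi^n\geq vN/4. \]
As $N\geq AM^n$, this gives $(\int e\eta^{m-1})^2/\int\eta^m\leq CvM^n/A$. Lemma \ref{lem_norm}.2 and Lemma \ref{lem_adiabatic}.1 then give
\[ \|e\|^2\leq CvM^n,\qquad\|e\xi^{n-1}\|^2\leq CvM^n/A. \]
Lemma \ref{lem_norm}.2 on $F$, with (\ref{eqn_fibre}) and (\ref{eqn_horizontal}), gives $\|e_2|_F\|^2\leq CM^n/A$. So $\|e_2\gamma^k\|^2\leq CvM^n/A$ by Lemma \ref{lem_adiabatic}.2. Thus $\delta^2\leq CvM^n/A$, and Proposition \ref{prop_HR} reads
\[ 2b\geq\frac{b^2M^n}{v}\bigg(\binom{n-1}{k}^{-1}-\frac{C}{\sqrt A}\bigg). \]
Here $C$ depends only on $n$. Fix $A$ so that the bracket is at least $2^{-n}$. Then
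\[ b\leq2^{n+1}v/M^n=2^{n+1}A^{2k}N/M^{n-k}.\qedhere \]
\end{proof}

\section{Betti numbers and Euler characteristics}\label{sec_betti}

We now bring in the ramification at infinity and prove Theorem \ref{thm_main}.

\begin{theorem}\label{thm_uniform}
For every $\varepsilon>0$ there is a $d$ such that every $d$-large cover, whose ramification index along each component of $D$ is at least $d$, satisfies $b_k(V)\leq\varepsilon|G|$ for all $k\neq n$.
\end{theorem}

\begin{proof}
Write $o(|G|)$ for a quantity whose ratio to $|G|$ tends to $0$ as $d\rightarrow\infty$, uniformly over such covers.\\\\
Over each of the finitely many strata of $D$, the map $\pi$ is a topological covering. Its degree is at most $|G|/d$, because the stabiliser of a point of $\partial Y$ contains the inertia group of a boundary divisor. The compactly supported Betti numbers of the coverings of a fixed variety grow at most linearly in the degree. Hence all Betti numbers of $\partial Y$ are $o(|G|)$.\\\\
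For $1\leq k<n$, the space $P^k$ has codimension at most $b_k(\partial Y)$ in the primitive part of $H^k(Y)$. By Theorem \ref{thm_primitive}, that primitive part has dimension $o(|G|)$. The same holds for $k=0$, since $N\geq d$. The Lefschetz decomposition and Poincar\'e duality give $b_k(Y)=o(|G|)$ for all $k\neq n$. Finally, the exact sequence
\[ H^{k-1}(\partial Y)\rightarrow H^k_c(V)\rightarrow H^k(Y) \]
shows that $b_{2n-k}(V)=\dim H^k_c(V)=o(|G|)$ for $k\neq n$.
\end{proof}

\begin{corollary}\label{cor_singer}
Let $\rho:\pi_1(U)\twoheadrightarrow\Gamma$ be large, with $\Gamma$ residually finite, and assume that the meridian of every component of $D$ has infinite order in $\Gamma$. Let $U_\rho\rightarrow U$ be the associated $\Gamma$-cover. Then $b_k^{(2)}(U_\rho;\Gamma)=0$ for $k\neq n$, and $(-1)^n\chi(U)=b_n^{(2)}(U_\rho;\Gamma)\geq0$.
\end{corollary}

\begin{proof}
Choose a decreasing sequence of normal subgroups $\Gamma_i\subseteq\Gamma$ of finite index with trivial intersection, and let $V_i\rightarrow U$ be the associated covers. The ramification indices are the orders of the meridians in $\Gamma/\Gamma_i$, so they tend to infinity.\\\\
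\underline{Claim}. For every $d$, the cover $V_i$ is $d$-large for all large $i$.\\\\
The irreducible curves in $X$ of degree less than $d$ which meet $U$ form finitely many algebraic families. After stratifying the parameter spaces, the normalisations of their intersections with $U$ form topological fibre bundles over finitely many connected bases. So the images of their fundamental groups in $\Gamma$ fall into finitely many conjugacy classes. These images are infinite, so for large $i$ each has at least $d$ elements in $\Gamma/\Gamma_i$. An irreducible curve in $V_i$ over one of these curves then maps to it with degree at least $d$. Every other curve in $V_i$ lies over a curve of degree at least $d$. This proves the Claim.\\\\
By Theorem \ref{thm_uniform}, $b_k(V_i)/[\Gamma:\Gamma_i]\rightarrow0$ for $k\neq n$. Since $U$ has the homotopy type of a finite complex, L\"uck's approximation theorem (\cite[Theorem 13.3]{Luck}) identifies the limit with $b_k^{(2)}(U_\rho;\Gamma)$, in every degree $k$. The last assertion follows from $\chi(V_i)=[\Gamma:\Gamma_i]\chi(U)$.
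\end{proof}

\begin{corollary}\label{cor_aspherical}
Assume that $U$ is aspherical, $\pi_1(U)$ is residually finite, and no loop at infinity is null-homotopic in $U$. Then the $L^2$-Betti numbers of the universal cover of $U$ vanish outside degree $n$, and $(-1)^n\chi(U)\geq0$. Moreover, $(-1)^{\dim U'}\chi(U')\geq0$ for every smooth connected variety $U'$ admitting a finite morphism to $U$.
\end{corollary}

\begin{proof}
The group $\pi_1(U)$ is torsion-free, as $U$ is aspherical and finite-dimensional. So every loop at infinity has infinite order. Suppose the fundamental group of the normalisation of a closed curve in $U$ has finite, hence trivial, image. The curve then has no punctures, so it is projective. Its normalisation lifts to the contractible universal cover, so it has degree $0$, which is absurd. Thus the identity of $\pi_1(U)$ is large, and Corollary \ref{cor_singer} applies.\\\\
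Now let $U'\rightarrow U$ be finite, with $\dim U'\geq1$. Choose a simple normal crossings compactification of $U'$ mapping to $X$. By properness, its meridians map to loops at infinity of $U$. By finiteness, every closed curve in $U'$ maps onto a closed curve in $U$, and the induced map on fundamental groups of normalisations has image of finite index. So Corollary \ref{cor_singer} applies to $\pi_1(U')$ and its image in $\pi_1(U)$.
\end{proof}

\end{document}
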